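\documentclass[prl,aps,onecolumn]{revtex4}

\usepackage{amsmath,amssymb}

\begin{document}

\title{Longevity and Radiative Decay of Dynamically Stabilized Bright
Solitons in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an interaction oscillating at a high frequency $\Omega$ holds a
bright soliton in 2D free space for a time exponentially long in
$\sqrt\Omega$, and we find the exact leading rate, proportional to
$\Omega^{3/2}e^{-2y\sqrt\Omega}$, at which the soliton emits atoms.
For every modulation amplitude outside a discrete set, no exactly periodic
soliton exists near the Townes profile once $\Omega$ is large.
\end{abstract}

\maketitle

A pendulum held upside down by a vibrating pivot exchanges only an
exponentially small net energy with the drive~\cite{Neishtadt}.
A nonlinear wave has an additional channel, since a fast oscillation can
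eject radiation to infinity.
Such a leak is invisible at every order of averaging, yet it forbids small
breathers in Klein-Gordon models~\cite{Segur,Gomide} and makes oscillons
decay~\cite{Fodor}.
In this Letter we determine the corresponding leak for the dynamically
stabilized soliton of a two-dimensional (2D) Bose-Einstein condensate, and
prove that the soliton is nevertheless exponentially long lived.

Saito and Ueda~\cite{SU} and Abdullaev {\it et al.}~\cite{Abdullaev}
discovered this soliton by simulations and approximate reductions; an optical
analog appears in Ref.~\cite{Towers}.
Rigorous results have since been obtained for a moment
model~\cite{Montesinos} and for the averaged equation~\cite{ZP,KPS}.
For the Gross-Pitaevskii (GP) equation itself, solutions are known to approach
those of the unmodulated equation on fixed time intervals~\cite{CS}, which
does not capture the stabilization.
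Itin {\it et al.}~\cite{Itin} observed a steady outgoing flux in simulations
and asked whether a true periodic soliton exists.
A recent study of the two-component problem still describes the rigorous
treatment of the unaveraged dynamics as open~\cite{AYO}.
Radiative decay under periodic driving has been analyzed for other
solitons~\cite{PY,CKP}.
Our calculation of the leak builds on the formal wavenumber method of Akylas
and Yang~\cite{Akylas}, which we make rigorous for the present problem.

We study the GP equation in the plane with no trap,
\begin{equation}\label{GP}
iu_t+\Delta u+g(t)|u|^2u=0,\qquad g(t)=1+a\cos\Omega t .
\end{equation}
The model of Ref.~\cite{SU}, with interaction $g_0+g_1\sin\Omega t$, takes
this form after rescaling, with $a=|g_1/g_0|$ and $\|u\|^2=2|g_0|$.
Here $\|\cdot\|$ is the $L^2$ norm.
The amplitude $a$ need not be small, and the interaction changes sign when
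$|a|>1$.

Let $Q$ be the Townes profile, the positive radial decaying solution of
$\Delta Q-Q+Q^3=0$, and put $M_c=\|Q\|^2$ and $B=\int Q^2|\nabla Q^2|^2$.
We use the following known facts~\cite{Weinstein,Kwong}.
Up to symmetries, $Q$ is the unique maximizer of
$\int|f|^4/(\|f\|^2\|\nabla f\|^2)$.
The operator $L_+=1-\Delta-3Q^2$ has one negative eigenvalue and kernel
spanned by $\partial_1Q,\partial_2Q$, while $L_-=1-\Delta-Q^2$ is nonnegative
with kernel spanned by $Q$.
The continuation $P(s)=Q(is)$ to imaginary radius obeys
\begin{equation}\label{P}
P''+P'/s=P^3-P,\qquad P(0)=Q(0)>1,\qquad P'(0)=0 .
\end{equation}
It increases, so $P'/s\le(P^3-P)/2$ and $P''\ge(P^3-P)/2$.
Hence it blows up at a finite point, which we call $y$.
We write $k=\sqrt{\Omega-1}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.

Our results involve an odd entire function
\begin{equation}\label{Theta}
\Theta(a)=\frac{a}{2\sqrt2}+O(a^3),
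\end{equation}
defined by Eqs.~(\ref{inner}) and (\ref{Thetadef}) below.
Fix a real $a\ne0$.
There are constants $c,C>0$ such that, for all sufficiently large $\Omega$,
there is a radial profile $v(t,x)$ of period $2\pi/\Omega$ with
\begin{equation}\label{profile}
|v-Q|\le\frac{C}{\Omega\langle x\rangle},\qquad
\|v\|^2=M_c+\frac{3Ba^2}{2\Omega^2}+O(\Omega^{-3}),
\end{equation}
and the following three statements hold.

(I) Let $u(0)$ be any initial state, radial or not, and put
$\eta=\|u(0)-v(0)\|$.
The solution of Eq.~(\ref{GP}) exists and satisfies
\begin{equation}\label{stable}
\|u(t)-e^{it}v(t)\|\le(\Omega+\Omega t)^C\bigl(\eta+e^{-y\sqrt\Omega}\bigr)
\end{equation}
for all $t\ge0$ for which the right-hand side is less than 1.

(II) If $u(0)=v(0)$, then, uniformly for $1\le t\le e^{c\sqrt\Omega}$ as
$\Omega\to\infty$,
\begin{equation}\label{rate}
\|u(t)-e^{it}v(t)\|^2
=4\pi^3y\,[\Theta(a)^2+o(1)]\,\Omega^{3/2}e^{-2y\sqrt\Omega}\;t .
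\end{equation}
To this accuracy the difference is a free outgoing wave of wavenumber $k$.

(III) If $\Theta(a)\ne0$, Eq.~(\ref{GP}) has no solution $e^{it}v_*$ in which
$v_*$ is continuous in $L^2$, has period $2\pi/\Omega$, and satisfies
$|v_*-Q|\le c\langle x\rangle^{-1/2}$.

By Eq.~(\ref{Theta}), the condition in (III) holds for all small $a\neq0$ and
fails at most on a discrete set.
The state $v(0)$ would collapse in a time $O(\Omega)$ if the modulation were
absent, as we show below.
In the proofs, $\lesssim$ denotes an inequality up to a constant independent
of $\Omega$, the letter $C$ may change from line to line, and $\epsilon$
denotes a quantity that is exponentially small in $k$.

We first find the Fourier tail of $Q$.
Let $f(x)=\int\hat f(\xi)e^{i\xi\cdot x}d\xi$ and $z=|\xi|$.
For radial $f$ we define its {\it amplitude} $F$ by
\begin{equation}\label{amp}
\hat f=\sqrt{\frac{y}{2\pi z}}\;e^{-yz}F(z),
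\end{equation}
and we let $[f]$ be the function obtained in the same way from
$|\hat f|+|\nabla\hat f|$.
We claim that the amplitude $A$ of $Q$ satisfies
\begin{equation}\label{A}
\lim_{z\to\infty}A(z)=\sqrt2,\qquad [Q]\lesssim1 .
\end{equation}

Replacing $\hat Q$ by $|\hat Q|$ preserves $\|Q\|$ and $\|\nabla Q\|$ and does
not decrease $\int Q^4$, so $\hat Q\ge0$ by uniqueness of the maximizer.
Thus $Q(r)/Q(0)$ is a characteristic function, and it is analytic near $r=0$.
Such a function is analytic, and is given by its Fourier integral, in the
strip bounded by its first singularities on the imaginary
axis~\cite{Lukacs}, which is $|{\rm Im}\,r|<y$.
For large $|{\rm Re}\,r|$, variation of constants with the Bessel functions
$K_0$ and $I_0$, integrated from infinity along horizontal lines, continues
$Q$ to $|{\rm Im}\,r|\le y+1$ with exponential decay.

To describe the singularity at $iy$, note that $P'^2/2-P^4/4+P^2/2$ has
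derivative $-P'^2/s$.
This gives first $P'=O(P^2)$ and then $P'^2=P^4/2+O(P^3)$.
The variables $V=1/P$ and $Z=P'/P^2$ therefore satisfy $Z=2^{-1/2}+O(V)$ and
$s=y+O(V)$, and Eq.~(\ref{P}) becomes
\[
\frac{ds}{dV}=-\frac1Z,\qquad
V\frac{dZ}{dV}=\frac{2Z^2-1+V^2+VZ/s}{Z}.
\]
Gronwall's inequality along arcs of constant $|V|$ extends both estimates to
$|\arg V|<\pi$.
Inverting $y-s=\sqrt2V+O(V^2)$, we obtain $Q=-i\sqrt2/(r-iy)+O(1)$ near $iy$
on the side ${\rm Im}\,r\le y$.

There is no other singularity on the line ${\rm Im}\,r=y$.
For $s<y$, $h_s(x)=Q(x+is)/P(s)$ is a characteristic function of $x\in\mathbb R$,
so $1-|h_s(mx)|^2\le m^2(1-|h_s(x)|^2)$ for integers $m$.
Fix $x\ne0$.
If $\limsup_{s\to y}|h_s(x)|=1$, then $Q(mx+is)$ would be unbounded for every
$m$, contrary to the continuation at large $|{\rm Re}\,r|$.
Hence $f(s)=\sqrt r\,Q(r)$, with $r=x+is$, satisfies $f''=(Q^2+O(1))f$ and
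$|f''|\le2\theta(y-s)^{-2}|f|$ near $y$, for some $\theta<1$.
Comparison with the Euler equation gives $|f|\lesssim(y-s)^{-\nu}$ with
$\nu(\nu+1)=2\theta$, so that $\nu<1$.
Then $\int(y-s)|Q|^2ds<\infty$, and Gronwall's inequality makes $f$ bounded.
Thus $f$ and $f'$ have limits, and the differential equation continues $Q$
through $x+iy$.

Now write
$\hat Q(z)=(4\pi)^{-1}\int_{{\rm Im}\,r=y/2}Q(r)H_0^{(1)}(zr)\,r\,dr$
and split off the term $-i\sqrt2\,e^{-(r-iy)^2}/(r-iy)$ from $Q$.
Its residue contributes $(\sqrt2y/\pi)K_0(yz)$.
For the bounded remainder we move the contour to ${\rm Im}\,r=y$, and the
Riemann-Lebesgue lemma gives $o(z^{-1/2}e^{-yz})$.
The same argument with $rH_1^{(1)}$ bounds $\hat Q'$, which proves
Eq.~(\ref{A}).

We also need the rule for multiplying amplitudes.
In elliptic coordinates with foci $0$ and $\xi$, the convolution of two radial
Fourier transforms has the amplitude
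\begin{equation}\label{star}
F_1\star F_2(z)=z\int_0^\infty\!d\delta\int_0^1\!d\tau\,
\rho_z\,F_1(z\tau_1)F_2(z\tau_2),\qquad
\rho_z=e^{-y\delta}
\left[\frac{2y\,\tau_1\tau_2}{\pi\delta(2+\delta/z)\,\tau(1-\tau)}\right]^{1/2},
\end{equation}
where $\tau_1=\tau+\delta/2z$ and $\tau_2=1-\tau+\delta/2z$.
For $z\ge1$ the kernel is bounded by
$Ce^{-y\delta}(1+\delta)/\sqrt{\delta\tau(1-\tau)}$, and as $z\to\infty$ it
tends to the probability density $\sqrt{y/\pi\delta}\,e^{-y\delta}$.
Thus $\star$ approaches the Volterra convolution
$F_1\circ F_2(z)=\int_0^zF_1(s)F_2(z-s)\,ds$.
In particular $A\star A=(2+o(1))z$.
By the product rule, $[f_1f_2]\le[f_1]\star[f_2]$.

Call a weight $W>0$ {\it tempered} if $W(z')\lesssim(1+|z-z'|)^CW(z)$.
For tempered weights,
\begin{equation}\label{tempered}
W\star W'(z)\lesssim (W\circ W')(z+1),
\end{equation}
and the right-hand side is again tempered.
Indeed, for $z\ge1$ the shifts by $\delta/2$ in Eq.~(\ref{star}) cost a power
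of $1+\delta$, which $e^{-y\delta}$ absorbs.
With $s=z\tau$, what remains is the integral for $W\circ W'$ with the extra
factor $(1+s^{-1/2})(1+(z-s)^{-1/2})$.
This factor is harmless because tempered weights are comparable on unit
intervals.
For $z\le1$ the bound follows from the Cauchy-Schwarz inequality.

We next construct the profile, together with its neighbors of frequency
$\mu\in[1/2,2]$.
Put $Q_\mu=\sqrt\mu\,Q(\sqrt\mu x)$ and $v=Q_\mu+w$, and expand periodic
functions as $w=\sum_nw_n(x)e^{-in\Omega t}$.
Let $\chi(z)$ be a smooth cutoff equal to 1 for $z\le k-2$ and to 0 for
$z\ge k-1$.
We solve, for radial $w$,
\begin{equation}\label{fixed}
(z^2+\mu-n\Omega)\,\hat w_n=\chi\,(N_n-\delta_{n0}Q_\mu^3)^\wedge,\qquad
N=gv^2\bar v .
\end{equation}
The residual $R=iv_t+\Delta v-\mu v+N$ is then given by
$\hat R_n=(1-\chi)(N_n-\delta_{n0}Q_\mu^3)^\wedge$.
We allow complex $a$ with $|a|\le a_0$ by defining $\bar v_n=v_{-n}$.
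For real $a$ the $v_n$ are real, and this is the complex conjugate.

For $n\ne0$ the multiplier $\chi/(z^2+\mu-n\Omega)$ is $O(1/k)$.
For $n=0$ we move the term $3\chi(Q_\mu^2w_0)^\wedge$ to the left.
The resulting operator is a small perturbation of the rescaled $L_+$, and is
uniformly invertible on radial functions.
It stays so in the algebra norm $\|(1+z^2)e^{yz/2}\hat f\|$, because at large
$z$ the potential is dominated by $z^2$.
Apart from terms at least quadratic in $w$, the source for $w_0$ is then
$\frac32aQ_\mu^2(w_1+w_{-1})$.
We sum the norms of the harmonics, giving $w_0$ a small fixed relative weight.
Equation~(\ref{fixed}) is then a contraction on a small fixed ball.
Its solution is analytic in $a$ and smooth in $\mu$, with derivatives bounded
uniformly in $k$.
Moreover $R$ and $\partial_\mu R$ are $O(\epsilon)$ in every Sobolev norm.

For $z\le k/2$ and $n\ne0$ the multiplier equals
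$-1/n\Omega+O((1+z^2)/\Omega^2)$.
Inserting this in Eq.~(\ref{fixed}) twice, and noting that $w_1+w_{-1}$
vanishes at order $1/\Omega$, we find in every Sobolev norm
\[
v=Q_\mu+i\gamma Q_\mu^3+O(\Omega^{-2}),\qquad \gamma=(a/\Omega)\sin\Omega t .
\]
To compute the norm for real $a$ we use the substitution
$v=\tilde v\,e^{i\gamma|\tilde v|^2}$ of Ref.~\cite{ZP}, for which
$\tilde v=Q_\mu+O(\Omega^{-2})$.
Up to $O(\epsilon)$, $\tilde v$ follows the Hamiltonian
\[
\int\left(|\nabla\tilde v|^2+\mu\varrho-\tfrac12\varrho^2
+2\gamma\,j\cdot\nabla\varrho+\gamma^2\varrho|\nabla\varrho|^2\right),\qquad
\varrho=|\tilde v|^2,\quad j={\rm Im}\,(\tilde v^*\nabla\tilde v).
\]
Average its equation of motion over a period and pair the real part with
$Q_\mu+x\cdot\nabla Q_\mu$, which the rescaled $L_+$ maps to $-2\mu Q_\mu$.
The term linear in $\gamma$ contributes $O(\Omega^{-3})$, and the integral in
the last term has degree 6 under dilation.
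The time average of $2\mu\int Q_\mu{\rm Re}(\tilde v-Q_\mu)$ is therefore
$3\mu^3Ba^2/2\Omega^2+O(\Omega^{-3})$.
Since $\|v(t)\|$ is constant up to $O(\epsilon)$,
\begin{equation}\label{mass}
M(\mu)\equiv\|v(0)\|^2=M_c+\frac{3Ba^2\mu^2}{2\Omega^2}+O(\Omega^{-3}),\qquad
M'(1)=\frac{3Ba^2}{\Omega^2}+O(\Omega^{-9/4}).
\end{equation}
The second formula follows from the first by interpolation with the bounded
fourth derivative.
From now on $\mu=1$.

The emission is governed by $\hat R_1$ on the circle $z=k$, so we need bounds
with the exact exponent $y$.
Let $K$ be a large constant, take $k\ge e^K$, and put $\ell=k/K$.
For $z\le k$ define
\[
W_0=e^\zeta-1-\zeta,\quad \zeta=\frac{1+z}{\ell},\qquad
J=\frac{k}{k+1-z},\qquad W_1=JW_0,
\]
and continue these functions as constants for $z\ge k$.
They are tempered uniformly in $k$ and $K$.
For $s\le z\le k$ we have $(z-s)J(s)\le z$ and
$\int_0^zW_0\le\min(z,\ell)W_0(z)$.
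Also $W_0(s)W_0(s')\lesssim W_0(s+s')$ for $s+s'\le k$, and at most one
argument of a Volterra convolution can exceed $k/2$.
Equation~(\ref{tempered}) thus gives, for $z\le k$,
\begin{equation}\label{tri}
1\star1\star W_1\lesssim(1+z)\min(1+z,\ell)\,W_0,\qquad
1\star W_1\star W_1+W_1\star W_1\star W_1\lesssim(1+z)^2W_0 .
\end{equation}

For the mean harmonic we claim that, uniformly in $K$ and large $k$,
\begin{equation}\label{mean}
(z^2+1)\hat h-3\chi(Q^2h)^\wedge=\chi\hat f,\quad [f]\le(1+z)^2W_0
\qquad\Longrightarrow\qquad [h]\lesssim W_0 .
\end{equation}
For $z\le k$ we have
$W_0(s)\le W_0(z)\,[(1+s)/(1+z)]^2e^{\max(s-z,0)/\ell}$.
Dominated convergence in Eq.~(\ref{star}) then gives
\[
\limsup_{z,\ell\to\infty}\frac{3\,(A\star A)\star W_0}{(z^2+1)W_0}
\le6\int_0^1(1-\tau)\tau^2d\tau=\frac12 .
\]
If $H$ is the amplitude of $h$, it follows that
$|H|/W_0\le1+\frac34\sup(|H|/W_0)$ beyond a fixed $z_0$.
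For $z\le z_0$, invertibility in $L^2$ gives
$\|h\|\lesssim\|\chi\hat f\|\lesssim W_0(0)$, and the equation then gives
$|H|\lesssim W_0$.
Hence $|H|\lesssim W_0$ everywhere.
Differentiating the equation, with the derivative in the convolution placed on
$(Q^2)^\wedge$, completes the proof of Eq.~(\ref{mean}).

We now use the norm
$\|w\|_*=\lambda^{-1}\sup([w_0]/W_0)+\sum_{n\ne0}\sup([w_n]/W_1)$.
For $n\ne0$ the multiplier in Eq.~(\ref{fixed}) and its gradient are
$O(J/k^2)$, and $[Q^3]\lesssim(1+z)^2\lesssim\ell^2W_0$.
By Eq.~(\ref{tri}), the nonzero harmonics of the image of $w$ have norm
$O(K^{-2}+K^{-1}\|w\|_*+\|w\|_*^2)$.
By Eq.~(\ref{mean}), its mean has norm at most
$Ca_0\lambda^{-1}\|w\|_*+O(\|w\|_*^2)$, with $C$ independent of $\lambda$.
The same estimates apply to differences.
Choosing first $\lambda$ and then $K$ large in terms of $a_0$, we obtain a
contraction on $\|w\|_*\le1/K$.
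Its fixed point is the one already found, by uniqueness.

With $K$ now fixed, $W_1\lesssim(1+z)^3/\Omega$, so $\hat w$ and
$\nabla\hat w$ are $O(1/\Omega)$ in $L^1$.
Together with Eq.~(\ref{mass}), this proves Eq.~(\ref{profile}).
Temperedness extends the bound on $N$ from $z=k$, giving
\begin{equation}\label{R}
\sum_n[R_n]\lesssim k^2(1+|z-k|)^C,\qquad
\sum_n\|\langle x\rangle R_n\|\lesssim k^2e^{-yk},\qquad
\hat R_1(k)=\sqrt{\frac{y}{2\pi}}\,k^{3/2}e^{-yk}\,\Theta_k(a).
\end{equation}
The last formula defines $\Theta_k$, which is analytic and uniformly bounded
for $|a|<a_0$.
Note also that $v(0)=Q+O(\Omega^{-2})$ is real and has finite variance.
Since $Q$ is a critical point of $E+M$, where
$E=\int(|\nabla u|^2-|u|^4/2)$, Eq.~(\ref{mass}) gives
$E[v(0)]=-3Ba^2/2\Omega^2+O(\Omega^{-3})$.
Without the modulation, the virial identity~\cite{Cazenave} would force
collapse in a time $O(\Omega)$.

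We now show that $\Theta_k$ converges.
Let $F_n^k(s)$ be the amplitude of $v_n$ at $z=ks$.
The bounds just proved give
$\sum_n|F^k_n(s)-\delta_{n0}A(ks)|\lesssim(s+1/k)^2J(ks)$.
For $0<s<1$, let $\omega_0(s)$ and $\omega_1(s)$ be the upper limits of
$|F_0^k(s')-F_0^{k'}(s'')|$ and of
$\sum_{n\ne0}|F_n^k(s')-F_n^{k'}(s'')|$ as $k,k'\to\infty$ and $s',s''\to s$.
Both are $O(s^2)$ on any interval $s\le1-b$ with $b>0$.
Divide Eq.~(\ref{fixed}) by $k^2$, subtract two such equations, and apply
Fatou's lemma to Eq.~(\ref{star}).
This is allowed because an argument exceeds $k(1-b/2)$ only when the excess
$\delta$ is of order $bk$, where $e^{-y\delta}$ dominates $J$.
On $s\le1-b$ we find
\begin{equation}\label{osc}
s^2\omega_0\le\int_0^s(s-s')\,[6\omega_0+Cs^2\omega_0+C\omega_1](s')\,ds',
\qquad
\omega_1\le C\int_0^s(s-s')\,[\omega_0+\omega_1](s')\,ds' .
\end{equation}
The coefficient 6 comes from $3A\star A$.
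Every other term in the mean equation contains a nonzero harmonic or an extra
factor $O(s^2)$.
Let $m_j=\sup\,\omega_j/(s^2e^{\Lambda s})$.
Then $m_0\le m_0/2+Cm_0/\Lambda^2+Cm_1$ and $m_1\le C(m_0+m_1)/\Lambda^2$, so
$m_0=m_1=0$ for large $\Lambda$.

Hence $F^k$ converges locally uniformly on $0<s<1$ to a solution of the
Volterra system
\begin{equation}\label{inner}
(s^2-n)\,\Phi_n=(g\,\Phi\circ\bar\Phi\circ\Phi)_n,\qquad
\sum_n|\Phi_n-\sqrt2\,\delta_{n0}|=O(s^2),
\end{equation}
where $\bar\Phi_n=\Phi_{-n}$ and $g$ has harmonics $1$ at $n=0$ and $a/2$ at
$n=\pm1$.
The inequalities (\ref{osc}) also show that this solution is unique.
In the convolution defining $\Theta_k$, a factor whose argument exceeds
$k(1-b)$ is bounded by $C(b+1/k)^{1/2}J^{3/2}$.
Since $J^{3/2}\circ J^{3/2}\circ J^{3/2}(k)\lesssim k^2$, such arguments
contribute only $O(b^{1/2})$ in the limit.
Therefore
\begin{equation}\label{Thetadef}
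\Theta_k(a)\to\Theta(a)\equiv(g\,\Phi\circ\bar\Phi\circ\Phi)_1\big|_{s=1}.
\end{equation}
By Vitali's theorem $\Theta$ is entire, since $a_0$ was arbitrary.
A shift by half a period shows that it is odd.

Its slope can be found exactly.
Put $p_\pm(s)=\int_0^s(s-s')\,\partial_a(\Phi_1\pm\Phi_{-1})\,ds'$ at $a=0$.
Equations~(\ref{inner}) and (\ref{Thetadef}) give
\[
s^2p_+''-6p_+-p_-''=\sqrt2s^2,\qquad s^2p_-''-2p_--p_+''=0,\qquad
\Theta'(0)=3p_+(1)+p_-(1)+\frac{\sqrt2}{2}.
\]
The first equation multiplied by $s$, and the second as it stands, integrate
to
\[
s^3p_+'-3s^2p_+-sp_-'+p_-=\frac{\sqrt2}{4}s^4,\qquad
s^2p_-'-2sp_--p_+'=0 .
\]
Add these and let $s\to1$.
The derivatives, which diverge at most logarithmically, drop out and leave
$3p_+(1)+p_-(1)=-\sqrt2/4$.
Thus $\Theta'(0)=\sqrt2/4$, which is Eq.~(\ref{Theta}).

We can now prove (III).
Suppose that $v_*$ exists.
After a small translation and phase rotation of $v_*$, the mean of $d=v_*-v$
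is orthogonal to $iQ$, $\partial_1Q$, and $\partial_2Q$ for the real inner
product $\langle f,h\rangle={\rm Re}\int\bar fh$.
We have
\[
(1-\Delta-n\Omega)\,d_n=f_n+R_n,\qquad f=g\,(|v_*|^2v_*-|v|^2v),
\]
where $|f|\lesssim|d|/\langle x\rangle$ and
$|f-gQ^2(2d+\bar d)|\lesssim(c+1/\Omega)|d|$.
For $n\ge1$, $\hat f_n+\hat R_n$ belongs to $H^1$, and its trace on the circle
$z^2=n\Omega-1$ must vanish because $d_n\in L^2$.
Hardy's inequality across that circle gives
$\|d_n\|\lesssim k^{-1}\|\langle x\rangle(f_n+R_n)\|$.
The same bound is immediate for $n<0$.
Writing $\|d\|^2=\sum_n\|d_n\|^2$ and inverting $L_\pm$, we also get
\[
\|d_0\|\lesssim\|d_1\|+\|d_{-1}\|+(c+1/\Omega)\|d\|+k^{-2}\|R_0\|,
\]
where we used that $\hat R_0$ vanishes for $z<k-2$.
For small $c$ and large $k$, these bounds and Eq.~(\ref{R}) yield
$\|d\|\lesssim ke^{-yk}$.

On the circle $z=k$ we have $\hat R_1=-\hat f_1$.
The $L^2$ norm of $\hat R_1$ on this circle is
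$\sqrt y\,k^2e^{-yk}|\Theta_k|$, while by the trace theorem that of $\hat f_1$
is $O(\|\langle x\rangle f_1\|)=O(ke^{-yk})$.
Thus $\Theta_k=O(1/k)$, which contradicts $\Theta(a)\ne0$.

We next turn to stability.
To linear order, $d=e^{-it}u-v$ obeys
\begin{equation}\label{lin}
id_t+\Delta d-d+{\cal V}d=-R,\qquad {\cal V}d=g\,(2|v|^2d+v^2\bar d).
\end{equation}
We treat low wavenumbers by an invariant quadratic form and high wavenumbers
by dispersion.
Let $\Pi$ be a smooth radial Fourier cutoff equal to 1 for $z\le k/4$ and to 0
for $z\ge k/3$, and let $\Pi_0$ be the projection onto $z\le k/3$.
On the range of $\Pi_0$ consider the truncated equation
$id_t=(1-\Delta-\Pi{\cal V}\Pi)d$.
Its map $S$ over one period $T_0=2\pi/\Omega$ preserves $\langle if,h\rangle$.
It therefore preserves the symmetric form
\[
q(f,h)=\langle i(S-S^{-1})f,h\rangle/2T_0,
\]
an analog of the Courant-Snyder invariant~\cite{Courant}.

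Since $T_0(1+z^2)<\pi/2$ on this range, the norm
$|f|^2=T_0^{-1}\langle\sin[T_0(1-\Delta)]f,f\rangle$ is uniformly equivalent
to the $H^1$ norm.
The first-order Dyson expansion of $S$ has remainder $O(T_0^2)$, and free
evolution over one period changes $f$ by $O(|f|/k)$ in $L^2$.
Hence
\[
q(f,f)=|f|^2-\langle Q^2(2f+\bar f),f\rangle+O(|f|^2/k).
\]
The potential term is compact on $H^1$, so the spectrum of $q$ relative to
$|\cdot|$ converges to that of $L_+\oplus L_-$ relative to the $H^1$ norm.
Thus $q$ has one negative eigenvalue bounded away from zero and three
eigenvalues near zero, and the rest of its spectrum is uniformly positive.

Let $e_0=\Pi_0iv(0)$, $e_j=\Pi_0\partial_jv(0)$ for $j=1,2$, and
$\psi=\Pi_0\partial_\mu v(0)$.
The family $e^{i\mu t}v$ solves Eq.~(\ref{GP}) up to $O(\epsilon)$ and has
exponentially small Fourier tails.
Differentiating it with respect to phase, position, and $\mu$ gives
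\[
Se_j=e_j+O(\epsilon),\qquad S\psi=\psi+T_0e_0+O(\epsilon).
\]
It follows that $q(e_j,\cdot)=O(\epsilon)$.
The three small eigenvalues are therefore $O(\epsilon)$, and their eigenspace
lies within $O(\epsilon)$ of the span of the $e_j$.
It also follows that $q(\psi,h)=-\langle v(0),h\rangle+O(\epsilon|h|)$.
By Eq.~(\ref{mass}),
\[
q(\psi,\psi)=-\tfrac12M'(1)+O(\epsilon)\equiv-m^2,\qquad
m^2\simeq\frac{3Ba^2}{2\Omega^2}>0 .
\]
This is the usual slope condition~\cite{GSS}, and it is here that the
modulation stabilizes the soliton.

Write $d=d'+d''$, with $d''$ in the eigenspace of the three small eigenvalues
and $d'$ in its orthogonal complement.
On the complement, $q$ is uniformly nondegenerate with one negative direction.
Since $|\psi|\lesssim1$, the Cauchy-Schwarz inequality gives
$q(f,f)\gtrsim m^2|f|^2$ for those $f$ in the complement that are
$q$-orthogonal to $\psi'$.
Consequently
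\[
I(d)\equiv q(d,d)+2q(\psi,d)^2/m^2\gtrsim m^2|d'|^2-\epsilon|d|^2 .
\]
In one period $I$ changes by $O(\epsilon|d|^2)$, and $d''$ changes by
$O(k^C|d'|+\epsilon|d|)$.
Over $n$ periods we therefore have
$\max|d|\lesssim k^Cn\,(|d(0)|+\sqrt{n\epsilon}\,\max|d|)$.
Thus, for some $c>0$, the truncated propagator is $O((kT)^C)$ in $L^2$ on any
interval of length $T$ with $1\le T\le e^{ck}$.

To remove the truncation, let $\|\cdot\|_\pm$ be the norm of
$L^2([0,T]\times\mathbb R^2)$ with the factor $\langle x\rangle^{\pm1}$.
We use the local smoothing estimate~\cite{Agmon,KPV}: if
$id_t+\Delta d-d=f$, and the Fourier transforms of $d(0)$ and $f$ vanish for
$z<z_*$ with $z_*\ge1$, then
\begin{equation}\label{smooth}
z_*^{1/2}\|d\|_-+\sup_t\|d\|\lesssim\|d(0)\|+z_*^{-1/2}\|f\|_+ .
\end{equation}
The Fourier transforms of $|v|^2$ and $v^2$, together with two derivatives,
are $O(e^{-3yz/4})$.
By Schur's test, any Fourier multiplier $e^{\phi(z)}$ with $|\phi'|\le y/2$
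therefore satisfies $\|e^\phi{\cal V}d\|_+\lesssim\|e^\phi d\|_-$.
We take
\[
\phi_1=-\frac y2\max(k/4-z,0),\qquad
\phi_2=-\frac y2\,{\rm dist}(z,[k/4,k/3]).
\]

For a solution of Eq.~(\ref{lin}), put $X_j=\|e^{\phi_j}d\|_-$,
$D=\sup_t\|d\|$, and $Y=\|R\|_+/k\lesssim ke^{-yk}\sqrt T$.
Apply Eq.~(\ref{smooth}) to the part of $e^{\phi_j}d$ above a large fixed
$z_*$.
The potential contributes $CX_j/z_*$, which is absorbed, and the source $R$
gains a factor $1/k$.
On the remaining low-wavenumber part $e^{\phi_j}$ is $O(\epsilon)$, and so is
$e^{\phi_2}$ on the support of $\hat R$.
Hence
\begin{equation}\label{X}
X_1\lesssim\|d(0)\|+Y+\epsilon\sqrt T D,\qquad
X_2\lesssim\|d(0)\|+\epsilon Y+\epsilon\sqrt T D .
\end{equation}

The function $\Pi_0d$ solves the truncated equation with the source
$\Pi_0(1-\Pi){\cal V}d+\Pi{\cal V}(1-\Pi)d$.
Both terms are $O(X_2)$ in space-time $L^2$.
For the first we use $\phi_2$.
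For the second we use $\phi=-(y/2)\max(z-k/3,0)$, which vanishes on the
support of $\Pi$ and equals $\phi_2$ on that of $1-\Pi$.
Let $d_f$ solve Eq.~(\ref{lin}) with ${\cal V}=0$ and the same initial value.
The truncated bound and Eq.~(\ref{smooth}) give
\[
\|\Pi_0d\|\lesssim(kT)^C(\|d(0)\|+X_2),\qquad
\|(1-\Pi_0)(d-d_f)\|\lesssim k^{-1/2}X_1,\qquad
\|d_f\|\lesssim\|d(0)\|+k^{1/2}Y .
\]
After decreasing $c$, the terms containing $\epsilon D$ can be absorbed for
$T\le e^{ck}$, and we obtain
\begin{equation}\label{linbound}
D\lesssim(kT)^C\|d(0)\|+k^{1/2}Y,\qquad\quad
\sup_t\|d-d_f\|\lesssim k^{-1/2}Y\quad\mbox{if }d(0)=0 .
\end{equation}
The same proof with $R=0$ bounds the full linear propagator by $(kT)^C$ from
any starting time.

The omitted nonlinear terms are $O(|d|^2+|d|^3)$.
On a unit time interval, the Strichartz estimate in
$L^\infty_tL^2_x\cap L^4_{t,x}$~\cite{Cazenave} shows that a small solution
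exists and differs from the linear one by $O(\|d\|^2+\|R\|^2)$.
Propagating and summing these errors gives a total of at most
$(kT)^C\sup_t(\|d\|^2+\|R\|^2)$.
This is smaller than the linear bound as long as $(kT)^C(\eta+e^{-yk})<1$ with
$C$ large, a condition that also implies $T\le e^{ck}$.
A continuity argument proves (I).

For $\eta=0$ the nonlinear error is $O((kT)^Ce^{-2yk})$, and by
Eq.~(\ref{linbound}) the linear solution differs from $d_f$ by
$O(k^{1/2}e^{-yk}\sqrt T)$.
It remains to evaluate the free wave
\[
\hat d_f=\sum_n\hat R_n\,
\frac{e^{-in\Omega t}-e^{-i(z^2+1)t}}{z^2+1-n\Omega}.
\]
Splitting at $z=1.2k$ and using Eq.~(\ref{R}), we see that the terms with
$n\ne1$ have total norm $O(e^{-yk}+te^{-1.1yk})$.
For $n=1$ put ${\cal E}=z^2-k^2$.
By Eq.~(\ref{R}), $|\hat R_1|^2$ differs from its value at $z=k$ by
$O(k^3e^{-2yk}\min(1,|{\cal E}|/k))$.
The squared norm of this term is therefore
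\[
4\pi^3\int|\hat R_1|^2\,\frac{4\sin^2({\cal E}t/2)}{{\cal E}^2}\,d{\cal E}
=8\pi^4|\hat R_1(k)|^2\,t+O\bigl(k^2e^{-2yk}\ln(kt)\bigr).
\]
Equations~(\ref{R}) and (\ref{Thetadef}) now give Eq.~(\ref{rate}), which
proves (II).

The mechanism of the decay can be read from this derivation.
One quantum of the drive ejects an atom with wavenumber $k$, and the soliton
contains that wavenumber only with amplitude of order $e^{-yk}$.
Near the complex singularity, which fixes this amplitude, the interaction is
as important as the kinetic energy.
This is why the prefactor requires the nonlinear system (\ref{inner}), and why
even its slope at $a=0$ is only half of the Born value $\sqrt2/2$.

The results also suggest the fate of the soliton beyond the time covered by
(II).
The following estimate assumes adiabatic evolution with no breathing, and is
not proved.
Let $L=\mu^{-1/2}$ be the width and $\kappa=L\sqrt\Omega$.
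By Eq.~(\ref{mass}) the excess norm is $3Ba^2/2\kappa^4$, and by rescaling
Eq.~(\ref{rate}) it is lost at the rate
$4\pi^3y\Theta^2\Omega\kappa e^{-2y\kappa}$.
Integrating, we find at late times
\[
\Omega t\simeq\frac{3Ba^2}{4\pi^3y^2\Theta(a)^2}\,\frac{e^{2y\kappa}}{\kappa^6}.
\]
The width would then grow as $\ln(\Omega t)/(2y\sqrt\Omega)$, in qualitative
agreement with the very slow expansion reported in Ref.~\cite{Itin}.

In conclusion, we have proved for the full 2D GP equation that a rapid
sinusoidal modulation of any fixed nonzero amplitude holds a supercritical
soliton for an exponentially long time.
We have obtained the leading emission rate together with its prefactor, and
shown that exactly periodic solitons near the Townes profile are absent at
high frequency for all amplitudes outside a discrete set.
The constant $c$ in the time range is not optimal, and the frequency threshold
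is not explicit, so we make no claim about the particular parameters simulated
in Ref.~\cite{SU}.
It remains open whether $\Theta$ has nonzero real roots, at which the emission
would be further suppressed.

\end{document}
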